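# Cylindrical ends of self-shrinkers can neither open nor close

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ends and the entropy of an embedded self-shrinker of finite genus in $\mathbb R^3$ are locally rigid, with no hypothesis on the ends. Consequently, closed embedded shrinkers of genus $g$ form a compact space, and bounds on genus and entropy leave only finitely many entropy values. We also obtain a convergence rate at every singularity of an embedded surface. The main step shows that a nonzero Stokes constant of the translator equation obstructs, at finite order, any opening or capping of a cylindrical end.

## 1. Introduction

A *shrinker* is a smooth, connected, properly embedded surface $\Sigma\subset\mathbb R^3$ with $\mathbf H+x^\perp/2=0$. It is a critical point of
$$F(M)=\int_M e^{-s},\qquad s=|x|^2/4,$$
and its entropy is $F(\Sigma)/4\pi$. Let $\mathcal S(g,\Lambda)$ be the set of shrinkers of genus at most $g$ and entropy at most $\Lambda$. Convergence means smooth convergence with multiplicity one on compact sets.

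**Previous results.** Colding and Minicozzi [CM1] proved that $\mathcal S(g,\Lambda)$ is compact. Sun and Wang [SW] proved that no genus is lost in the limit and that the number of ends is bounded. L. Wang [W] proved that each end is smoothly asymptotic to a regular cone or to a round cylinder.

Local convergence gives little control at infinity. Closed shrinkers might grow ever longer fingers, or conical ends might become ever thinner, leaving a cylindrical end in the limit. Accordingly, the compactness theorem of Ding and Xin [DX] for closed shrinkers assumes a diameter bound. Ilmanen's conjecture [I], that only the cylinder has a cylindrical end, would exclude these degenerations, but it is open. Hoffman, Martín and White [HMW] point out that cylindrical ends have not been excluded even for known examples of low genus.

We exclude the degenerations without settling that conjecture.

**Theorem A.** *Suppose $\Sigma_n\to\Sigma$ in $\mathcal S(g,\Lambda)$. For all large $n$, $F(\Sigma_n)=F(\Sigma)$, and there is a diffeomorphism $\Sigma\to\Sigma_n$ taking conical ends to conical ends and cylindrical ends to cylindrical ends. The curvatures of the $\Sigma_n$ are uniformly bounded on all of $\mathbb R^3$.*

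**Corollary B.**

1. *The closed embedded shrinkers of genus $g$ form a compact space in the $C^\infty$ topology. In particular, their diameter is bounded in terms of $g$ alone.*
2. *On $\mathcal S(g,\Lambda)$, the entropy takes finitely many values and the curvature is uniformly bounded. The subset with prescribed numbers of conical and cylindrical ends is compact.*

Part 2 follows from Theorem A and [CM1]. For part 1, the first eigenvalue of the drift Laplacian of a closed shrinker is at least $1/4$ [DX]. The Yang–Yau argument then gives $F\le32\pi(g+1)$, and Theorem A applies. Part 1 is the analogue for shrinkers of the Choi–Schoen compactness theorem.

**Theorem C.** *Let $M_\tau$ be the rescaling, about a spacetime point, of a unit-regular integral Brakke flow of finite entropy in $\mathbb R^3$. Suppose one tangent flow is a multiplicity-one shrinker $\Sigma$ of finite genus. Then for some $\vartheta=\vartheta(\Sigma)>0$,*
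$$\int_\tau^\infty\Psi(M_{\tau'})\,d\tau'\le C\tau^{-\vartheta},\qquad \Psi(M)^2:=\int_M|\mathbf H+x^\perp/2|^2e^{-s}.$$
*On every compact set, $M_\tau\to\Sigma$ in every $C^l$ norm at rate $O(\tau^{-\vartheta/2})$.*

By Bamler–Kleiner [BK], this covers every singularity of the innermost and outermost flows of a closed embedded surface.

Such rates were known for compact shrinkers [Sch], cylinders [CM2] and asymptotically conical shrinkers [ChS]. Colding and Minicozzi [CM3] report that uniqueness of tangent flows in the remaining case has recently been announced. I recall this as work of OpenAI, but have not been able to consult it, and its methods may overlap with ours. I claim no novelty for qualitative uniqueness. To my knowledge, Theorem A, Corollary B and the rate in the remaining case are new.

**Method.** As in Simon [Si], we reduce $F$ to a function of finitely many variables $(\alpha,b)$. Here $\alpha_i$ measures the opening of the $i$-th cylindrical end. The reduced function is only a formal series $\widehat F$ in $\alpha$. When $\alpha_i>0$, the end would close up near $s=1/\alpha_i$. We continue it past this point on either side in the complex $s$-plane, and compute the exponentially small difference between the two values of $F$. That difference is incompatible with a formal arc of critical points on which $\alpha\ne0$. Hence a power of $|\alpha|$ is bounded by the gradient, and the classical Łojasiewicz inequality applies to a finite truncation of $\widehat F$.

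Matching at a complex singularity is an idea from exponential asymptotics [KS]. Using Stokes phenomena to exclude formal identities is in the spirit of [RSS]. Section 6 follows the extension and improvement scheme of [CM2, ChS].

Throughout, $\Sigma$ is fixed and has $k\ge0$ cylindrical ends. The letters $C,c$ denote positive constants, which may change from line to line.

## 2. The ends

### 2.1 Equations

Near a cylindrical end, write a surface as
$$X=2\sqrt s\,\big(\rho\cos\theta,\rho\sin\theta,\sqrt{1-\rho^2}\big).$$
For an *opening parameter* $a$, put
$$q=\frac1s-a,\quad \sigma=-\log q,\quad \varepsilon=\frac{d\sigma}{ds}=\frac{(q+a)^2}{q},\quad 2\rho^2=qe^{2u}.$$
The cylinder is $a=u=0$. Set
$$P=e^{2u}(1-2u_\sigma),\qquad W^2=1+\frac{u_\theta^2+\frac12\varepsilon e^{-2u}P^2}{1-\rho^2},\qquad V=(1-\rho^2)W.$$
Then $F=2\iint e^{-s}\rho W\,ds\,d\theta$. Its Euler–Lagrange equation is
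$$\Big(\frac{u_\theta}V\Big)_\theta-\varepsilon\Big(\frac PV\Big)_\sigma+\frac{u_\theta^2+P+\rho^2-W^2}V=0.\tag{1}$$

We allow $a$ and $u$ to be complex, and let $s$ run along a complex curve $s(\xi)$. Put $\kappa=d\sigma/d\xi$, $\nu=1/s'(\xi)=\varepsilon/\kappa$, and
$$Ju=(u,u_\theta,u_\xi,u_{\theta\theta},\nu u_{\xi\theta},\nu u_{\xi\xi}).$$
Multiplied by $\kappa/2$, equation (1) becomes
$$E(u):=\nu u_{\xi\xi}-u_\xi+\kappa(\tfrac12u_{\theta\theta}+u)+\tfrac\kappa4(q-\varepsilon)+\mathcal N=0.\tag{2}$$
Here $\mathcal N$ is a convergent power series in $(q,\varepsilon,\varepsilon_\sigma,Ju)$ with no terms of degree below two. Its coefficients depend only on $\kappa,\kappa'$. Note that $|\varepsilon_\sigma|\lesssim|q|+|\varepsilon|$.

For $\Sigma$ itself take $a=0$ and $s=e^\xi$. The flow $\sqrt{-t}\,\Sigma$, translated along the axis, converges smoothly to the shrinking cylinder. So all $(\xi,\theta)$-derivatives of the corresponding function $u_\Sigma$ tend to zero.

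On a conical end, use Fermi coordinates $du^2+h(\theta,u)^2d\theta^2$ about the link in $S^2$. Then
$$F=2\iint e^{-s}\big(h^2+u_\theta^2+4s^2h^2u_s^2\big)^{1/2}ds\,d\theta.$$
Here we take $\xi=-1/(2s)$, so $\nu=2\xi^2$. Away from the origin the self-similar flow of this end is smooth up to $t=0$. Hence $u_\Sigma$ is smooth up to $\xi=0$, where it vanishes. The equation is analytic in $Ju$, with smooth coefficients. Up to lower-order terms and coefficients vanishing at $\xi=0$, its linearization is $\nu\partial_\xi^2-\partial_\xi+\frac12\partial_\theta^2$.

The asymptotic cones and rays of different ends are disjoint away from the origin:

- Two cones cannot meet, by the strong maximum principle at $t=0$.
- A ray cannot meet a cone, since the conical sheet moves by $O(|t|)$ while the tube has radius about $\sqrt{2|t|}$.
- If two cylindrical ends shared a ray, the difference $w>0$ of their functions $u$ would tend to zero. A decreasing linear function of $\xi$ would touch $w$ from below at an interior point. There $w_\theta=0$, $w_\xi<0$ and $\nabla^2w\ge0$, contradicting the difference of the two equations (2).

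### 2.2 Contours on a cylindrical end

Fix $K$, and let $S,Y$ be large. Constants may depend on $K$, but not on $S$ or $Y$. Put $\xi_1=0.9\log S$. Let $\chi_1$ increase from $0$ to $1$ on $[\xi_1,\xi_1+20]$ with slope at most $1/10$. Given $T,\beta,q_*$, define
$$1/s(\xi)=(e^{-\xi}-\chi_1e^{-T})e^{i\beta\chi_1}+\chi_1(a+q_*).$$
Thus $s=e^\xi$ for $\xi\le\xi_1$. After turning, $q=q_*+(e^{-\xi}-e^{-T})e^{i\beta}$ follows a straight line. The *endpoint* is $s_*=s(T)=1/(a+q_*)$.

The contour is *admissible* if $|a|\le K/S$, $S/K\le e^T\le S^2/Y$, and for $\xi\le T+1/K$,
$$|s|\le KS,\quad K^{-1}\le|q|e^\xi\le K,\quad \operatorname{Re}\kappa\ge K^{-1},\quad \operatorname{Re}\nu\ge|\nu|/K.$$
Then $|q|+|\varepsilon|\lesssim e^{-\xi}+S^{-2}e^\xi$, and the derivatives of $\kappa$ and $\log\nu$ are bounded.

On the straight part, $\kappa=e^{-\xi+i\beta}/q$ and $1/\nu=s^2e^{-\xi+i\beta}$. So the four displayed conditions hold, for suitable $K$, provided that $|q_*|\asymp e^{-T}$, $|s_*|\asymp S$, and
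$$|\beta|\le3\pi/8,\qquad |\beta-\arg q_*|,\ |\beta+2\arg s_*|\le\pi/2-c.\tag{3}$$

To avoid boundary conditions, we extend (2) to all large $\xi$ as
$$\chi E(u)+(1-\chi)\big(\nu_*u_{\xi\xi}-u_\xi+\tfrac12u_{\theta\theta}+u\big)=0.\tag{4}$$
Here $\chi$ decreases from $1$ to $0$ on $[T,T+1/K]$, and $\nu_*\asymp|\nu(T)|$ is a positive constant. This equation again has the form (2), with modified $\nu,\kappa$ and with the last two terms multiplied by $\chi$. The *data* of the contour are $T,\beta,\log q_*,\log\nu_*,\chi$. All estimates below persist under small complex perturbations of the data.

The *real contour* $R_S$ has $s=e^\xi$, $T=\log S$ and $\nu_*=1/S$. It is admissible when $|a|\lesssim1/S$ and $S\operatorname{Re}a\le1-c$. We also allow $R_\infty$, for which $a=0$ and there is no cutoff.

### 2.3 Linear estimates and decay

Let $\|v\|_{\mathcal X}=\|Jv\|_{H^2(d\xi\,d\theta)}$, and let $\|v\|_\xi$ be the same norm over $[\xi,\xi+1]\times S^1$. In two dimensions $H^2$ is an algebra, so the equations above define holomorphic maps from small balls in $\mathcal X$ to $H^2$.

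**Lemma 1.** *Let $\mathcal P=\nu\partial_\xi^2-\partial_\xi+\frac\kappa2\partial_\theta^2+c$ on $\mathbb R\times S^1$, with coefficients depending only on $\xi$ and bounded by $K$ in $C^2$. Suppose $\operatorname{Re}\kappa\ge1/K$ and $\operatorname{Re}\nu\ge|\nu|/K$. Suppose that for each frequency $n$, the function $c_n=c-\kappa n^2/2$ satisfies $|\operatorname{Re}c_n|\ge1/K$.*

*If $|\nu|+|\nu'|\le\delta(K)$, then $\mathcal P:\mathcal X\to H^2$ has an inverse of norm at most $C(K)$. If $\nu(0)=0$ and all $\operatorname{Re}c_n<0$, the same holds on $\{\xi\le0\}$ with no boundary condition.*

*Proof.* Consider one mode, $\nu v''-v'+c_nv=f$, and use $L^2$ norms. Multiply by $\bar v$ and by $|\nu|\bar v''$, integrate, and take real parts. Since $\operatorname{Re}c_n$ has one sign,
$$(1+n^2)\|v\|\lesssim\|f\|+\sqrt\delta\,\|v'\|,$$
$$\|\nu v''\|^2+n^2\big\||\nu|^{1/2}v'\big\|^2\lesssim\|f\|^2+\delta\big(\|v'\|^2+(1+n^2)^2\|v\|^2\big).$$
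The equation bounds $\|v'\|$ by its other terms. So $\|Jv\|\lesssim\|f\|$.

Differentiating twice gives the $H^2$ estimate: each commutator either has the small factor $\nu'$ or has already been estimated. For existence, replace $\nu$ by $\nu+\delta'$, deform each mode to constant coefficients, and let $\delta'\downarrow0$.

On the half-line, the only boundary term is $-\frac12|v(0)|^2$, which has the favourable sign. This gives uniqueness. Existence follows by extension and restriction. ∎

Conjugation by a weight with logarithmic derivative $\mu$ replaces $c$ by $c-\mu$, up to $O(\nu)$ terms. Write $\bar u$ for the $\theta$-average of a solution $u$.

**Lemma 2.** *Suppose $u$ solves (4) for $\xi\ge\xi_0$, with $\xi_0$ large and $\sup\|u\|_\xi$ small. Then*
$$\|u-\bar u\|_\xi\lesssim e^{-3\xi/4},\qquad \|u\|_\xi\lesssim m(\xi):=e^{-0.7\xi}+(S^{-2}e^\xi)^{0.7}.$$

*Proof.* Put $r=\exp(-\int\operatorname{Re}\kappa)\asymp e^{-\xi}$. The difference between $u$ and any of its rotations solves a small homogeneous perturbation of $\mathcal Pv=0$, with $c=\kappa$. Cut it off at $\xi_0$ and apply Lemma 1 with weight $r^{3/4}$. To justify this, first let the weight grow like $r^{-1/4}$ beyond an arbitrarily distant point. The signs of $\operatorname{Re}c_n-\mu$ are unchanged for $-\frac34\le\mu/\operatorname{Re}\kappa\le\frac14$, so the estimates are uniform. Averaging over rotations gives the first bound.

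For $\bar u$, only the mode $n=0$ occurs, so we may use the weight $r^{0.7}+(S^2r)^{-0.7}$. The sources $|q|+|\varepsilon|$ on $\{\xi\le T+1/K\}$, and $e^{-3\xi/4}$, are bounded in this weighted $L^2$ norm. The remaining terms are absorbed. ∎

In particular, $\|u_\Sigma\|_\xi\lesssim e^{-0.7\xi}$. By interpolation, every derivative of $u_\Sigma$ is $O(e^{-0.6\xi})$.

## 3. The reduced functional

### 3.1 Constraints

Parametrize nearby surfaces by functions $v$ on $\Sigma$. On the ends take $u=u_\Sigma+v$, and on the compact part take normal graphs. Patch these by a partition of unity; we suppress signs due to coorientation. Use the $H^4$ norm on the compact part to define $\mathcal X$ globally. Let $\mathcal L$ be the linearized shrinker operator, normalized on the ends as in §2.1.

**Lemma 3.** *With growth weight $e^{\mu\xi}$ on the cylindrical ends, where $0\le\mu<1/2$, the operator $\mathcal L:\mathcal X\to H^2$ is Fredholm of index $-3k$.*

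*Proof.* Far out on each end, $\mathcal L$ differs from a model operator of Lemma 1 by a small operator plus a compact one. The model has $c=1-\mu$ on cylindrical ends and $c=-1$ on conical ends. Patching with an elliptic parametrix shows that $\mathcal L$ is Fredholm and can be deformed to equal the models on the ends.

Cutting along circles, where the operator is elliptic, and imposing Dirichlet conditions does not change the index. The compact piece has index zero. On an end, the model is onto before the boundary condition is imposed. A mode with $c_n<0$ has exactly one homogeneous solution in $\mathcal X$ with given boundary value, by Lemma 1 and the maximum principle. A mode with $c_n>0$ has no nonzero homogeneous solution in $\mathcal X$, because $\nu v'^2+c_nv^2$ is nondecreasing. The latter modes are $n=0,\pm1$ on each cylindrical end. ∎

Define $Dv$ to be $(v,\nabla v)$ on the compact part, $(v,v_\theta,\sqrt s\,v_s)$ on cylindrical ends, and $(v,v_\theta,sv_s)$ on conical ends. Put $\|v\|_G^2=\int_\Sigma|Dv|^2e^{-s}$.

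Since $\Sigma$ has bounded curvature, its Jacobi operator has discrete spectrum in Gaussian $L^2$. We can therefore choose independent, real, smooth, compactly supported densities $\psi_1,\dots,\psi_N$ such that the Hessian $F''$ is coercive on the kernel of
$$p(v)=\Big(\int\psi_jv\Big)_{j\le N}.$$
Enlarge this list so that it spans the image of $C_c^\infty$ in the cokernel of $\mathcal L$ for $\mu=0.45$.

On each cylindrical end, beyond the supports of the $\psi_j$, use a fixed cutoff to switch on the parameter $a_i$ and a rotation of the axis with parameter $\omega_i\in\mathbb C^2$.

By §2.1, the integrand of $F$ is $e^{-s}dA_\Sigma$ times a uniformly analytic function of $(\omega,Dv)$. Hence there is $\epsilon_0>0$ such that, at every complex graph with $|\omega|,|Dv|\le\epsilon_0$,
$$\operatorname{Re}F''(w,\bar w)\ge c\|w\|_G^2\quad\text{for compactly supported $w$ with }p(w)=0.\tag{5}$$
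Where $s$ is real and $|a|s$ is small, $a$ can be absorbed into $v$, so (5) still applies.

We solve the forced equation
$$\delta F/\delta v=\textstyle\sum_j\lambda_j\psi_j,\tag{6}$$
extended by (4). Write its normalized form as $\mathcal E(a,U)=0$, where $U=(v,\omega,\lambda)$.

Consider the linearization at $\Sigma$, with $s=e^\xi$ and $\mu=0.45$. For $|a|\le e^{-\xi}/10$, all terms of (2) are locally $O(e^{-0.7\xi})$. Cauchy's inequality gives
$$\partial_a\mathcal E=O(e^{0.3\xi}),\tag{7}$$
so $\partial_a\mathcal E$ lies in the weighted space.

The linearization of $(\mathcal E,p)$ in $(a,U)$ has index $-3k+k+2k=0$. It is injective. Indeed, the total graphical variation $w$ of a kernel element grows polynomially, so (5) gives $w=0$ and then $\lambda=0$. On a cylindrical end, $a$ and $\omega$ contribute terms of orders $s$ and $s^{1/2}$ to $w$, whereas $v=O(s^{0.45})$. So $a$, $\omega$ and $v$ vanish.

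Thus $p$ is a coordinate system on the space of linearized solutions. The functionals $a_i$ are independent on that space, by the choice of the $\psi_j$ and because $\partial_a\mathcal E$ lies in the closure of $C_c^\infty$. After a real linear change of the $\psi_j$, we may write $p=(p',b)$ with $p'=a$ on linearized solutions. Then
$$\mathcal B:U\mapsto\big(D_U\mathcal E\cdot U,\ b(v)\big)$$
is injective and has index zero. So it is invertible, for both $\mu=0$ and $\mu=0.45$.

### 3.2 Solutions

Let $\Gamma$ denote a choice of admissible contour on each cylindrical end. In the next proposition, $o(1)$ refers to $b\to0$ and $S,Y\to\infty$.

**Proposition 4.** *For small $b$ and large $S,Y$, equation (6) on $\Gamma$ has a unique small solution $U$ with $b(v)=b$. It is $o(1)$ in $\mathcal X$, holomorphic in $a,b$ and the data, and real when these are real.*

*Let $U_b$ be the solution on $R_\infty$, and put $\alpha=p'(U)-p'(U_b)$. In the norm with $\mu=0.45$, with the cylindrical ends truncated at $\xi_1-1$,*
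$$\|U-U_b\|\lesssim|a|+S^{-1.03},\qquad|\alpha-a|\le o(1)|a|+CS^{-1.03}.\tag{8}$$

*Proof.* At $U=0$, the error has $H^2$ norm $O(S^{-c}+Y^{-1})$. This follows from (7) for $\xi\le\xi_1$, and from (2) beyond.

The linearization is $\mathcal B+o(1)$ for $\xi\le\xi_1$. For $\xi\ge\xi_1/2$ it is within $o(1)$ of an operator from Lemma 1. Patch the inverses with cutoffs varying slowly over $[\xi_1/2,\xi_1]$. The commutators are $o(1)$, so the linearization has a uniformly bounded inverse. The holomorphic implicit function theorem gives $U$.

Estimate (7) also holds at $U_b$, by Lemma 2. Subtract the two equations on $\{\xi\le\xi_1\}$. By dominated convergence in the weighted norm,
$$(\mathcal B+o(1))(U-U_b)=\big(-a\cdot\partial_a\mathcal E(0,0)+o(1)|a|,\ 0\big).$$
Cut off on $[\xi_1-1,\xi_1]$. By Lemma 2, the commutator has weighted norm at most $Cm(\xi_1)e^{-0.45\xi_1}\lesssim S^{-1.035}$. Invert $\mathcal B$ and use $p'=a$ on linearized solutions to obtain (8). ∎

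Let $\Sigma_b$ be the surface given by $U_b=(v_b,\omega_b,\lambda_b)$. Then $\Sigma_0=\Sigma$, and for real $b$ the $k$ cylindrical ends remain cylindrical.

The pair $(\alpha,b)$ is an analytic coordinate system for $p$, independent of $\Gamma$. Admissibility survives a change of $a$ by $c/S$, with $q_*$ held fixed. If $|q_*|\asymp1/S$, we may instead hold $s_*$ fixed. By (8), Cauchy's inequality and the contraction principle, we may therefore prescribe $\alpha$ in place of $a$.

Let $F_\Gamma(p)$ be the Gaussian area of the resulting solution, with each cylindrical end stopped at $\xi=T$. It is holomorphic in $p$.

### 3.3 Varying the contour

The complex area integral is invariant under reparametrization. So, off the supports of the $\psi_j$, equation (6) implies stationarity under all complex variations. Along any path of $(p,\Gamma)$, the first variation formula gives
$$dF_\Gamma=\lambda\cdot dp+\sum_{\text{cyl. ends}}\Big(\Theta+O\big(|e^{-s_*}|e^{-3T/4}|d\omega|\big)\Big),\tag{9}$$
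where, at the endpoint,
$$\Theta=2e^{-s}\oint\rho\Big[\Big(W-\frac{\varepsilon e^{-2u}P^2}{2V}\Big)ds-\frac PV\,d\log\rho\Big]d\theta.$$
The error term in (9) is the flux of a rotation field. It vanishes when $u$ is independent of $\theta$, so Lemma 2 gives the stated bound.

Suppose $p$ is fixed and the data move with bounded speed. Apply Cauchy's inequality on complex discs tangent to the path. It shows that $dU$ and $d\log\rho$ are $O(1)$, and that $ds_*=O(S)$. Consequently, along such a path of length $O(\log S)$,
$$F_\Gamma(p)\text{ changes by }O\big(S^C\max|e^{-s_*}|\big),\tag{10}$$
where the maximum is over the path and over the ends.

Fix a small $\eta>0$. The functions $F^S=F_{R_S}$ are defined on
$$\Omega_S=\{\max_i|\alpha_i|<(1-\eta)/S,\ |b|<\delta\}.$$
Construct them first on slightly larger domains. Then (9), (10) and Cauchy's inequality give, for $S\le S'\le S+1$,
$$|\partial^j(F^{S'}-F^S)|\le S^{C_j}e^{-S}\ \text{ on }\Omega_{S'},\qquad \nabla_pF^S=\lambda+O(S^Ce^{-S}).\tag{11}$$
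By summation, every derivative of $F^S$ is bounded on $\Omega_S$ independently of $S$. The Taylor coefficients in $\alpha$ converge uniformly in $b$, at rate $S^Ce^{-S}$, and define
$$\widehat F\in\mathbb R\{b\}[[\alpha]].$$
By (10), $\widehat F$ does not depend on $\eta$ or on the cutoff $\chi$.

## 4. The jump across the tip

### 4.1 A Stokes constant

We will meet the equation of rotational translators in the form
$$\frac{dZ}{dQ}=2-2\sqrt{Z-Z^2/(2Q)},\qquad Z\approx1.\tag{12}$$
For large $R$, let $\mathcal U_\pm$ be the set of $Q$ such that the ray $Q+[0,\infty)e^{\pm11\pi i/20}$ misses $\{|Q|\le R\}$.

**Lemma 5.** *Equation (12) has solutions $Z_\pm=1+1/(2Q)+O(Q^{-2})$ on $\mathcal U_\pm$. The limit*
$$c_*=\lim_{Q\to+\infty}Q^{-1}e^Q(Z_--Z_+)$$
*exists and is nonzero.*

*Proof.* For $z=Z-1$, the equation reads $z'=-z+1/(2Q)+O(|z|^2+|Q|^{-2})$. Integration along the defining rays and the contraction principle give $Z_\pm$.

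The difference $d$ between $Z_\pm$ and any nearby solution satisfies
$$d'=\big(-1+Q^{-1}+O(|Q|^{-2}+|d|)\big)d.\tag{13}$$
Thus $Z_--Z_+=(\text{const}+o(1))Qe^{-Q}$ along each half of the real axis, and the constant vanishes only if the difference does. On the negative axis, boundedness forces $Z_-=Z_+$.

If also $c_*=0$, the two solutions patch to a holomorphic function $Z=\sum z_nQ^{-n}$ near infinity. Rewrite (12) as
$$Z=(1-Z'/2)^2+Z^2/(2Q).$$
This gives $z_0=1$ and $z_1=1/2$. Inductively, all $z_n$ are positive and $z_{n+1}\ge nz_n$. So the series diverges, a contradiction. ∎

### 4.2 The jump formula

Let $S\to\infty$, with $b\to0$ and $\alpha=O(1/S)$. Consider an end, whose index we omit, on which $|S\alpha-1|\le10^{-4}$.

Let $\Gamma(q_*)$ be the contour with $\beta=\frac12\arg q_*$, $e^{-T}=|q_*|$ and $\nu_*=e^T/S^2$. By (3), it is admissible when
$$|\arg q_*|\le3\pi/4,\qquad YS^{-2}\le|q_*|\le1/(10S).$$
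An admissible real contour with $q_*$ in this range can be deformed to $\Gamma(q_*)$ without moving its endpoint, by varying $T$, $\beta$ and $\nu_*$. Put
$$\Gamma^\pm=\Gamma\big(e^{\pm2\pi i/3}/(100S)\big).$$
Their endpoints satisfy $\operatorname{Re}s_*\ge1.004\,S$. Fix $0<c_0\le0.004$. On every other end, fix either one of its own contours $\Gamma^\pm$ or an admissible $R_{(1+c_0)S}$.

To locate the tip accurately, put $s_1=S^{0.85}$ and $S'=\lfloor S^{0.9}\rfloor$. Take the solution on $R_{S'}$ with parameter $p$. Let $\ell$ be the length of the radial projection to $S^2$ of its section $\{s=s_1\}$ on our end. Define
$$Q_1=\ell^2/(2\pi^2),\qquad B(p)=(1/s_1-Q_1)(1+Q_1).$$
This function is bounded and holomorphic on the larger domain $\Omega_{S'}$, and real for real $p$.

**Proposition 6.** *We have $B=\alpha+o(1/S)$, and*
$$F_{\Gamma^+}(p)-F_{\Gamma^-}(p)=\Big(\frac{\pi c_*}{\sqrt2}+o(1)\Big)s_1^{-1/2}e^{-1/B}+O\big(S^Ce^{-(1+c_0)S}\big).$$

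*Proof.* **Step 1: $Q_1$ is almost independent of the contour.** Each contour under consideration is joined to $R_{S'}$ by a path of length $O(\log S)$ that leaves $\{s\le S'\}$ real. Keep $p$ fixed along this path.

Write the variation of the surface as $w\,\partial_vX$ plus a complex tangential field. The tangential field vanishes on the supports of the $\psi_j$, and elsewhere it does not affect the equation. So
$$F''(w,\cdot)=\dot\lambda\cdot p(\cdot),\qquad p(w)=0,$$
and $w$ is bounded by $S^C$ in $H^1(\{s\le S'\})$. Test with $\zeta^2\bar w$, where $\zeta$ cuts off on $[S'-1,S']$. By (5), $\|\zeta w\|_G^2\le S^Ce^{-S'}$.

Length is unaffected by tangential variations. The trace inequality now shows that $Q_1$ changes by $O(e^{-S'/3})$.

**Step 2: the position of the tip.** Average (2) in $\theta$ and use Lemma 2:
$$\frac d{dq}(2q\bar u)=2(\bar u-\bar u_\sigma)=\frac{\varepsilon-q}2+O(m^2)=a+\frac{a^2}{2q}+O(m^2).$$
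At $s_1$ we have $Q_1=q(1+2\bar u+O(m^2))$ and $|q|m^2=O(S^{-2.04})$. Integrating from $s_1$ along the contour gives
$$a-2q\bar u=B-\frac{a^2}2\log(s_1q)+O\Big(\frac{|q|}S\Big)+S^{-2}\Big[O\big((S^2|q|)^{-0.4}\big)+o(1)\Big].\tag{14}$$
In particular, $B=\alpha+o(1/S)$. Put
$$\hat s=1/B+\tfrac12\log(s_1B^2),\qquad L=S^2|q_*|.$$
Evaluating (14) at the endpoint gives $1/a=\hat s+O(L^{0.3})$. Hence
$$s_*=\hat s-\frac{q_*}{a(a+q_*)}+O(L^{0.3}).\tag{15}$$

**Step 3: shrinking the detours.** Keep $\arg q_*=\pm2\pi/3$, and decrease $L$ from $S/100$ to a large fixed number $Y$. By (15), $\operatorname{Re}(s_*-\hat s)\ge L/3$.

The bound $s(T)-\hat s=O(L)$ holds for small complex perturbations of the data, with the same $\hat s$. So Cauchy's inequality gives $ds_*=O(L)\,d\log L$. Also $|\rho|\lesssim\sqrt L/S$ at the endpoint. By (9), this end contributes at most
$$C|Be^{-\hat s}|\int_Y^\infty L^{3/2}e^{-L/3}\frac{dL}L\lesssim|Be^{-\hat s}|e^{-Y/4}.$$
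Here and in the next step, the other ends contribute $O(S^Ce^{-(1+c_0)S})$.

**Step 4: the limit at the tip.** Join the two short detours by
$$q_*=YS^{-2}e^{i\phi},\qquad\beta=\phi/2,\qquad|\phi|\le2\pi/3.$$
The solutions are holomorphic in $\phi$ near this interval. Put $y=\hat s-s$ and $Q=qe^{2u}/B^2$.

For fixed $Y$, any sequence $S\to\infty$ has a subsequence along which $y$ and $Q$ converge in $C^1_{\rm loc}$, as functions of $(\xi-T,\theta)$. Their $\phi$-derivatives converge too. By Lemma 2, the limits are independent of $\theta$, and $u$ and $P-1$ are $O(Y^{-0.7})$. Equation (1) becomes
$$P=\frac{dQ}{dy},\qquad W^2=1+\frac{P^2}{2Q},\qquad\Pi_y+\Pi=W,\quad\text{where }\Pi=P/W.$$
Thus $Z=\Pi^2$ solves (12). Dividing (14) by $B^2$ gives the normalization
$$y-Q+\tfrac12\log Q\to0\quad\text{as }\xi-T\to-\infty.\tag{16}$$

Put $r=\sqrt{2Q}$ and $\Phi=r/W=\sqrt{r^2-\Pi^2}$. The rotation term in (9) is negligible, and
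$$\frac{\Theta}{Be^{-\hat s}}\to-2\pi e^y(\Pi\,dr+\Phi\,dy)=2\pi\big(\varpi-d(e^y\Phi)\big),\qquad\varpi:=e^y(d\Phi-\Pi\,dr).$$
At $\phi=\pm2\pi/3$, the endpoint has $\operatorname{Re}y\le-Y/3$. So the exact term contributes $O(e^{-Y/4})$.

**Step 5: the integral of $\varpi$.** In the coordinates $(y,r,\Phi)$, the limit equation is $d\Phi=\Pi\,dr$, $dy=(\Phi/\Pi)\,dr$. Direct calculation gives
$$d\varpi=e^y\big(dy-(\Phi/\Pi)\,dr\big)\wedge(d\Phi-\Pi\,dr).$$
Both $\varpi$ and $d\varpi$ annihilate the direction of the solution curves. By Stokes' theorem, we may slide the path of endpoints along these curves without changing $\int\varpi$.

Let $Z_\phi$ be the solution with parameter $\phi$, and let $Q_0$ be a distant point on its contour. By (13), $Z_\phi$ continues to the sector $Q_0+\{|\arg|\le2\pi/5\}$. In this sector,
$$c(\phi)=\lim_{Q\to\infty}Q^{-1}e^Q(Z_\phi-Z_+)$$
exists, locally uniformly in complex $\phi$. Since $dy/dQ=1-1/(2Q)+O(Q^{-2})$, normalization (16) holds throughout the sector.

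Slide the path to a fixed real $Q$, and let $Q\to+\infty$. Then
$$e^y\partial_\phi\Phi=-\frac{e^y\partial_\phi Z_\phi}{2\Phi}\to-\frac{c'(\phi)}{2\sqrt2},\qquad\text{so}\qquad\int\varpi=\frac{c(-2\pi/3)-c(2\pi/3)}{2\sqrt2}.$$

For $\phi=\pm2\pi/3$, the $Q$-contour starts near $Ye^{\pm2\pi i/3}$ and runs in a direction close to $e^{\pm\pi i/3}$. It stays in $\mathcal U_\pm$. Apply (13) to $Z_\phi-Z_\pm$ along it. Since $\operatorname{Re}Q\le-Y/3$ at the start,
$$c(2\pi/3)=O(e^{-Y/4}),\qquad c(-2\pi/3)=c_*+O(e^{-Y/4}).$$
Finally, $Be^{-\hat s}=s_1^{-1/2}e^{-1/B}$. Let $S\to\infty$ and then $Y\to\infty$. ∎

## 5. The opening is obstructed

**Theorem 7.** *If $\gamma=(\alpha(t),b(t))\in(t\,\mathbb R[[t]])^N$ satisfies $\nabla\widehat F(\gamma)=0$, then $\alpha(t)=0$.*

Suppose otherwise. After rescaling $t$,
$$\alpha_i(t)=c_it^d+O(t^{d+1}),\qquad c_i\in\mathbb R,\quad\max|c_i|=1.\tag{17}$$
Put $\mathbb D_n=\{|t|^d<(1-2\eta)/n\}$. We first replace $\gamma$ by holomorphic arcs that are critical up to a sharp exponential error.

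**Lemma 8.** *For large integers $n$ there are holomorphic maps $\gamma_n:\mathbb D_n\to\Omega_n$, real for real $t$, which satisfy (17) and $b=O(t)$ uniformly. On $\mathbb D_{n+1}$,*
$$|\gamma_{n+1}-\gamma_n|+|\nabla F^n(\gamma_n)|+|F^n(\gamma_n)-\widehat F(0)|\le n^Ce^{-n}.$$

*Proof.* **A nondegenerate system.** We use a device of Wilkie [Wi]. In this proof, $p_1,\dots,p_N$ denote the coordinates $(\alpha,b)$ in some order. Let $\mathcal R$ be the real algebra generated by $t$, $p$ and all derivatives of $\widehat F$. Let $\mathfrak p$ be its ideal of elements vanishing at $(t,\gamma(t))$.

Choose a maximal family $G_1,\dots,G_r\in\mathfrak p$ whose $p$-gradients along $\gamma$ are independent over $\mathbb R((t))$. Say that the minor $\Delta$ in $p_1,\dots,p_r$ is nonzero along $\gamma$. For $j>r$, Cramer's rule gives a derivation $D_j=\Delta\partial_j+\sum_{i\le r}(\cdots)\partial_i$ of $\mathcal R$ that kills $G_1,\dots,G_r$. By maximality, $D_j\mathfrak p\subset\mathfrak p$.

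Substitute $p_j=\gamma_j+t^My_j$ for $j>r$, with $M$ large. Newton's method in $\mathbb R[[t,y]]$ solves $G_1=\dots=G_r=0$ for $p_1,\dots,p_r$. On this family,
$$\Delta\,\partial_{y_j}G=t^MD_jG.$$
If the restrictions of the elements of $\mathfrak p$ had a least finite order of vanishing in $y$, this identity would lower it. So they all vanish identically.

Choose $y(t)\in t\,\mathbb R[[t]]$ so that $p_{r+1},\dots,p_N$ are polynomials in $t$. This gives a new real critical arc, still called $\gamma$ and still satisfying (17). Adding the polynomial equations, we obtain $G\in\mathcal R^N$ with $G(t,\gamma)=0$ and with $\det\partial_pG(t,\gamma)$ of finite order $l$. Multiplying one equation by $t^d$, we may assume $l\ge d$.

**Holomorphic solutions.** Correct $F^n$ by a real polynomial of size $n^Ce^{-n}$ so that it agrees with $\widehat F$ to a high fixed order. Let $G^n$ be the corresponding system. Let $\gamma_0$ be the Taylor polynomial of $\gamma$ of degree $2l+2$.

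Substitute $p=\gamma_0+t^{l+1}y$ in $G^n=0$, multiply by the adjugate of $\partial_pG^n(t,\gamma_0)$, and divide by $t^{2l+1}$. The system becomes $y=tH^n(t,y)$. By (11), the $H^n$ have uniformly bounded derivatives on $\mathbb D_n\times\{|y|<1\}$, and consecutive ones differ by $O(n^Ce^{-n})$. The contraction principle gives $\gamma_n$ and the bound on $\gamma_{n+1}-\gamma_n$. The Taylor coefficients of $\gamma_n$ converge to those of $\gamma$.

**Smallness.** Let $f_n$ be $F^n(\gamma_n)-\widehat F(0)$ or a component of $\nabla F^n(\gamma_n)$. Each Taylor coefficient $f_{n,j}$ tends to zero as $n\to\infty$, and $|f_{n+1}-f_n|\le n^Ce^{-n}$ on $\mathbb D_{n+1}$.

Let $r_n$ be the radius of $\mathbb D_n$. For $j\le dn$, telescope from $n$ to infinity. For $j>dn$, telescope from a fixed initial index to $n$. In both cases Cauchy's inequality and Stirling's formula give
$$|f_{n,j}|r_n^j\lesssim(C/n)^n+\sum_{i\ge1}i^Ce^{-i}\Big(\frac{i+1}n\Big)^n\lesssim n^{C'}e^{-n}.$$
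Summing the Taylor series on $\mathbb D_{n+1}$ costs one more factor of $n$. ∎

*Proof of Theorem 7.* Choose $t_0$ with $t_0^d=\pm1$ so that $I=\{i:c_it_0^d=1\}$ is nonempty. Choose $c_0\le0.004$ with $c_it_0^d\le1-3c_0$ for $i\notin I$. Put $\delta_1=c_0/100$. The number $\eta$ will be small in terms of $\delta_1$.

On the disc $\mathcal D=\{|x-S|<\delta_1S\}$, set
$$t=t_0x^{-1/d},\qquad p(x)=\gamma_{\lfloor0.8S\rfloor}(t).$$
For $i\in I$, we have $1/\alpha_i=x+o(S)$. Use $\Gamma^\pm$ on all ends in $I$, and $R_{(1+c_0)S}$ on the others. This defines two holomorphic functions on $\mathcal D$:
$$f_\pm(x)=F_{\Gamma^\pm}(p(x))-\widehat F(0).$$

**Upper bound.** Lemma 8 and Taylor's formula about $\gamma_n(t)$ give
$$|F^n(p(x))-\widehat F(0)|\lesssim S^C(e^{-n}+e^{-1.6S})\quad\text{for }0.8S\le n\le(1-3\eta)|x|.$$
This is where criticality of the arc is used.

Take $n=\lfloor(1-3\eta)\operatorname{Re}x\rfloor$, and deform $R_n$ to the contours defining $f_\pm$. On the ends outside $I$, move the endpoint to the right. On the ends in $I$, use the contours $\Gamma(q_*)$. Move the endpoint vertically to the height of the endpoint of $\Gamma^\pm$, which is about $\mp0.009S$, and then to the right.

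Along this path $\operatorname{Re}s_*\ge n$. Since $q_*=(x-s_*)/(xs_*)+o(1/S)$, we also have $|q_*|\asymp1/S$ and $|\arg q_*|\le3\pi/4$. If $\pm\operatorname{Im}x\ge0$, the vertical segment moves away from $x$, and the same holds for $n=\lfloor(1-3\eta)|x|\rfloor$. By (10),
$$|e^xf_\pm|\le e^{4\eta S}\ \text{ on }\mathcal D,\qquad|e^xf_\pm|\le e^{(4\eta-\delta_1^2/40)S}\ \text{ where }\pm\operatorname{Im}x\ge\delta_1S/4.$$
For small $\eta$, the two-constants theorem gives $|e^xf_\pm|\le e^{-cS}$ on the concentric disc $\mathcal D'$ of half the radius.

Apply Proposition 6 to the ends in $I$, one at a time. Since $1/B_i=x+o(S)$, we obtain on $\mathcal D'$
$$\sum_{i\in I}e^{-1/B_i}=o\Big(\max_{i\in I}|e^{-1/B_i}|\Big).\tag{18}$$

**The ends cannot cancel.** The function $B_i(p(x))$ differs from $B_i(\gamma_{S'}(t))$ by $O(S^Ce^{-S'})$. The latter is bounded and holomorphic on $\mathbb D_{S'}$, and real for real $t$. For $|t|\lesssim S^{-1/d}$, its Taylor polynomial of degree $40d$ approximates it within $O(S^{-4})$. Hence
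$$1/B_i=g_i(w)+o(1),\qquad w=S^{1/d}t,$$
where $g_i$ depends on $S$ but is a real rational function of bounded degree.

Normalize coefficients and pass to a subsequence. Off a finite set, each difference $g_i-g_j$ then behaves in one of two ways. Either it converges to a real rational function $g_{ij}$, or it equals $\Lambda_S(h_{ij}+o(1))$, where $\Lambda_S\to+\infty$ and $h_{ij}$ is a nonzero real rational function. The first alternative defines an equivalence relation $i\sim j$.

Each sum $\sum_{i\sim j}e^{-g_{ij}}$ is positive on the real axis, so it is not identically zero. No $\operatorname{Re}h_{ij}$ vanishes on an open set. Choose $w$, corresponding to a point of $\mathcal D'$, at which none of these functions vanishes. At $w$, one equivalence class dominates all the others, and its sum is comparable to its largest term. This contradicts (18). ∎

From now on, fix $\eta$ and take $\delta$ small.

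**Corollary 9.** *There is $\vartheta\in(0,1/2)$ with the following property. If $p\in\Omega_S$ is real, $S$ is large, and the solution on $R_S$ has $|\lambda|\le S^Ce^{-S/2}$, then*
$$|\alpha|\le e^{-cS},\qquad|F^S(p)-\widehat F(0)|\le e^{-(1+\vartheta)S/2}.$$

*Proof.* We use the real Nullstellensatz for formal power series [R, Ch. IV]. If $f$ vanishes on every real formal arc annihilating an ideal, then $f^{2l}$ plus a sum of squares lies in that ideal, for some $l$. By Theorem 7, there is therefore $l$ such that along every real formal arc
$$\operatorname{ord}\nabla\widehat F\le2l\operatorname{ord}\alpha.$$

Let $F_0$ be the truncation of $\widehat F$ at degree $2l+2$ in $\alpha$. It is real analytic and satisfies the same inequality on orders. The curve selection lemma gives $|\alpha|^{2l+1}\le|\nabla F_0|$ near $0$. By (11),
$$|F^S-F_0|\lesssim|\alpha|^{2l+3}+S^Ce^{-S},\qquad|\nabla F^S-\nabla F_0|\lesssim|\alpha|^{2l+2}+S^Ce^{-S}.$$
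Absorbing the term $|\alpha|^{2l+2}$, we find $|\alpha|^{2l+1}\le|\nabla F_0|\lesssim S^Ce^{-S/2}$. Łojasiewicz's inequality $|F_0-F_0(0)|\lesssim|\nabla F_0|^{1+c}$ finishes the proof. ∎

## 6. Proofs of Theorems A and C

All surfaces in this section are real and have uniformly bounded entropy.

For $|b|<\delta$, the surfaces $\Sigma_b$ have uniformly bounded curvature. On the compact part this is elliptic regularity. On the ends it follows from the interior estimates for the graphical flow $\sqrt{-t}\,\Sigma_b$. Since the asymptotic cones and rays are disjoint, the $\Sigma_b$ also have uniform tubular neighbourhoods.

Decrease $\epsilon_0$ so that pseudolocality applies below, and then decrease $\delta$ so that $|\omega_b|,|Dv_b|\le\epsilon_0/4$. Call $M$ *$S$-good* if $M\cap\{s\le S\}$ is a multiplicity-one graph $v$, with $a=0$ and $\omega=\omega_b$, such that
$$p(v)=(\alpha,b),\qquad|\alpha|\le S^{-2},\qquad|b|<\delta,\qquad|D(v-v_b)|\le\epsilon_0/2.$$

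**Lemma 10.** *Suppose $M$ is $S$-good, $S$ is large, and $\Psi(M)\le e^{-S/2}$. Then*
$$|\alpha|\le e^{-cS},\qquad|F(M)-F(\Sigma)|\lesssim e^{-(1+\vartheta)S/2}.$$
*Moreover, $\lambda_b$ and the Euclidean distance between the graphs $M$ and $\Sigma_b$ on $\{s\le0.9S\}$ tend to zero uniformly as $S\to\infty$.*

*Proof.* Take the solution on $R_S$ with the same $p$. By (8), its parameters satisfy
$$|a|+|\omega-\omega_b|+|\lambda-\lambda_b|\lesssim S^{-1.03}.$$
By (8) and Lemma 2, on $\{s\le S\}$ it is a graph $v_2$ in the same coordinates as $M$. Both $D(v_2-v_b)$ and its Euclidean distance from $\Sigma_b$ are $o(1)$.

Put $w=v-v_2$, so that $p(w)=0$. Let $\zeta$ cut off on $[S-1,S]$. Test the difference of the two first variations with $\zeta^2w$. The forcing term drops out, and (5) gives
$$\|\zeta w\|_G^2\lesssim S^C\big(\Psi(M)^2+e^{-S}\big)\lesssim S^Ce^{-S}.$$
Testing with fixed functions dual to the $\psi_j$ gives $|\lambda|\le S^Ce^{-S/2}$.

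The first variation at $v_2$ vanishes on $\zeta w$, and the Gaussian tails are $O(S^Ce^{-S})$. So $|F(M)-F^S(p)|\le S^Ce^{-S}$. Now apply Corollary 9. Taking $M=\Sigma$ and $S\to\infty$ identifies $\widehat F(0)$ with $F(\Sigma)$.

Finally, on $\{s\le0.9S\}$ the function $w$ is Lipschitz and has unweighted $L^2$ norm at most $S^Ce^{-S/20}$. So it is exponentially small there. ∎

**Lemma 11.** *Suppose $M_\tau$ satisfies the hypotheses of Lemma 10. The flow remains a smooth graph over the supports of the $\psi_j$ during $[\tau,\tau+2]$. For $\tau'\in[\tau+\frac12,\tau+2]$, the surface $M_{\tau'}\cap\{s\le1.2S\}$ is a graph with $|D(v-v_b)|=o(1)$ as $S\to\infty$.*

*Proof.* Undo the rescaling, so that $M_\tau$ is the slice at $t=-1$. Take a sequence of examples with $S_j\to\infty$, and points $x_j$ with $|x_j|^2/4\le0.8S_j$.

Since $\lambda_{b_j}\to0$, a subsequence of $\sqrt{-t}\,\Sigma_{b_j}-x_j$ converges on $[-1,-e^{-2}]$ to a smooth mean curvature flow of bounded curvature. It is a translated self-similar flow, a static plane, a shrinking cylinder, or empty. By Lemma 10, the translated initial surfaces of our flows have the same limit.

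For a uniform short time, pseudolocality [INS, Theorem 1.5] and unit regularity keep our flows locally graphical, with small gradient. Uniqueness of complete flows of bounded curvature [CY] identifies their limit with the flow above. By local regularity [Wh], the convergence is smooth for $t>-1$. Repeating the argument covers the whole time interval. Since the $x_j$ were arbitrary and $0.8e^{1/2}>1.2$, the lemma follows. ∎

*Proof of Theorem C.* By Huisken's monotonicity formula, $F(M_\tau)$ decreases to $F(\Sigma)$, and its drop bounds $\int\Psi^2$. Put $d_j^2=F(M_j)-F(M_{j+2})$. Choose $\tau_j\in[j,j+\frac12]$ with $\Psi(M_{\tau_{j+1}})\le2d_j$.

Fix a small $h>0$. Take $j_0$ large, along a sequence of times realizing the tangent flow $\Sigma$. Define
$$h_{j_0}=h,\qquad h_{j+1}=\max(h_j/2,\,2d_j),\qquad e^{-S_j/2}=h_j.$$
We may arrange that $M_{\tau_{j_0}}$ is $S_{j_0}$-good with $|b|<\delta/2$, that $\Psi(M_{\tau_j})\le h_j\le h$ for all $j\ge j_0$, and that $\sum h_j^2\le2h^2$.

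We prove by induction that $M_{\tau_j}$ is $S_j$-good. Suppose this holds up to $j$. By Lemma 11 and the flow equation, $p$ changes by $O(d_j)=O(h_{j+1})$ between $\tau_j$ and $\tau_{j+1}$. Since $S_{j+1}\le S_j+2$, Lemma 10 gives $|\alpha_{j+1}|\le S_{j+1}^{-2}$. Replacing $b_j$ by $b_{j+1}$ changes the reference graph on $\{s\le S_{j+1}\}$ by $o(1)$. By Lemma 11, it only remains to keep $|b|<\delta$.

Put $A_j=\sum_{i\ge j}h_i^2$. The recursion and Lemma 10 give
$$A_{j+1}\lesssim h_{j+1}^2+F(M_{j+1})-F(\Sigma)\lesssim h_{j+1}^{1+\vartheta}.\tag{19}$$
With $\vartheta'=\vartheta/(1+\vartheta)$, it follows that
$$h_i=\frac{A_i-A_{i+1}}{h_i}\lesssim A_i^{\vartheta'}-A_{i+1}^{\vartheta'}\qquad(j_0<i\le j+1).$$
So the total change in $b$ is $O(h^{2\vartheta'})$, which is less than $\delta/2$ for small $h$. This closes the induction.

By (19), $A_j-A_{j+1}\gtrsim A_j^{2/(1+\vartheta)}$. Hence $A_j\lesssim j^{-(1+\vartheta)/(1-\vartheta)}$, and
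$$\int_j^\infty\Psi\lesssim\sum_{i\ge j}h_i\lesssim A_j^{\vartheta'}\lesssim j^{-\vartheta}.$$
Since $S_j\to\infty$, the flow is eventually smooth with uniform estimates on each compact set. Its speed there is bounded in $L^2$ by $C\Psi$. So it converges at rate $\tau^{-\vartheta}$ in $L^2_{\rm loc}$, and the limit is $\Sigma$. Interpolation gives the $C^l$ rates. ∎

*Proof of Theorem A.* Fix a large $S_0$. For large $n$, the surface $\Sigma_n$ is $S_0$-good. It is a static rescaled flow with $\Psi=0$ and constant parameters $(\alpha,b)$. By Lemmas 10 and 11 and induction, it is $(S_0+j)$-good for every $j$.

Let $j\to\infty$ in Lemma 10. We obtain $F(\Sigma_n)=F(\Sigma)$ and $\Sigma_n=\Sigma_b$. The surfaces $\Sigma_b$ are diffeomorphic to $\Sigma$, have ends of the same types, and have uniformly bounded curvature. ∎

## References

- [BK] R. Bamler, B. Kleiner, *On the multiplicity one conjecture for mean curvature flows of surfaces*, arXiv:2312.02106.
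- [ChS] O. Chodosh, F. Schulze, *Uniqueness of asymptotically conical tangent flows*, Duke Math. J. 170 (2021).
- [CM1] T. Colding, W. Minicozzi, *Smooth compactness of self-shrinkers*, Comment. Math. Helv. 87 (2012).
- [CM2] T. Colding, W. Minicozzi, *Uniqueness of blowups and Łojasiewicz inequalities*, Ann. of Math. 182 (2015).
- [CM3] T. Colding, W. Minicozzi, *Level set method; partial regularity in $\mathbf R^3$*, arXiv:2611.18988.
- [CY] B.-L. Chen, L. Yin, *Uniqueness and pseudolocality theorems of the mean curvature flow*, Comm. Anal. Geom. 15 (2007).
- [DX] Q. Ding, Y. L. Xin, *Volume growth, eigenvalue and compactness for self-shrinkers*, Asian J. Math. 17 (2013).
- [HMW] D. Hoffman, F. Martín, B. White, *Generating shrinkers by mean curvature flow*, arXiv:2502.20340.
- [I] T. Ilmanen, *Lectures on mean curvature flow and related equations*, arXiv:2601.21952.
- [INS] T. Ilmanen, A. Neves, F. Schulze, *On short time existence for the planar network flow*, J. Differential Geom. 111 (2019).
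- [KS] M. Kruskal, H. Segur, *Asymptotics beyond all orders in a model of crystal growth*, Stud. Appl. Math. 85 (1991).
- [R] J. M. Ruiz, *The Basic Theory of Power Series*, Vieweg, 1993.
- [RSS] J.-P. Rolin, F. Sanz, R. Schäfke, *Quasi-analytic solutions of analytic ordinary differential equations and o-minimal structures*, Proc. London Math. Soc. 95 (2007).
- [Sch] F. Schulze, *Uniqueness of compact tangent flows in mean curvature flow*, J. Reine Angew. Math. 690 (2014).
- [Si] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).
- [SW] A. Sun, Z. Wang, *Compactness of self-shrinkers in $\mathbb R^3$ with fixed genus*, arXiv:1811.05387.
- [W] L. Wang, *Asymptotic structure of self-shrinkers*, arXiv:1610.04904.
- [Wh] B. White, *A local regularity theorem for mean curvature flow*, Ann. of Math. 161 (2005).
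- [Wi] A. Wilkie, *Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function*, J. Amer. Math. Soc. 9 (1996).
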